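\documentclass[11pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}

\title{Shattering at Every Degree:\\ The Distributed Lov\'asz Local Lemma in $(\log\log n)^{2+o(1)}$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The constructive Lov\'asz Local Lemma (LLL) needs $\Omega(\log\log n)$ rounds in the randomized $\mathsf{LOCAL}$ model. Shattering solves it in $O(d^2)+\Ot(\log^3\log n)$ rounds, where $d$ is the dependency degree. A recent amplification technique removes the dependence on $d$, at the price of a much larger power of $\log\log n$.

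We solve the LLL under the criterion $pd^{1000}<1$ in $(\log\log n)^{2+o(1)}$ rounds, for every $d$ and arbitrary events. The main ingredient is an almost lossless amplification step. It raises the exponent of the criterion to the power $\Omega(m)$ and stretches distances by only $O(m)$.

The exponent $2$ is a natural barrier. Any smaller exponent would derandomize all locally checkable problems faster than the best published method, which is network decomposition.
\end{abstract}

\section{Introduction}

Many randomized distributed algorithms succeed at a typical node and still fail somewhere in a large network. The Lov\'asz Local Lemma is the general tool for removing such failures. An instance has independent random variables and $n$ bad events. Each event has probability at most $p$ and shares variables with at most $d$ other events. The events are the nodes of the communication network, adjacent when they share a variable. The goal is an assignment that avoids all of them.

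Chang and Pettie~\cite{CP19} showed that this problem, under a polynomial criterion $pd^c<1$, is complete for sublogarithmic randomized computation on bounded-degree graphs. They conjectured that for constant $d$ the lower bound $\Omega(\log\log n)$ of~\cite{BFH16} is tight.

The shattering algorithm of Fischer and Ghaffari~\cite{FG17}, whose analysis was repaired by Ghaffari, Halld\'orsson, Maus and Nolin~\cite{GHMN26}, takes $O(d^2)+\Ot(\log^3\log n)$ rounds. In most applications $d$ grows with the maximum degree of the network, and the first term dominates. Flin, Ghaffari, Halld\'orsson, Maus and Nolin~\cite{FGHMN26} gave the first $\poly(\log\log n)$ bound for all $d$. Their running time is $(\log\log n)^{\log_2 23}$, about $(\log\log n)^{4.5}$, multiplied by the cost of two $\poly(\log\log n)$-round subroutines. They do not optimize this exponent and mention that it can be improved. This leaves the question of how close to the lower bound one can get with no assumption on the degree.

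\subsection{Our Contribution}

\begin{theorem}\label{thm:main}
There is a randomized $\mathsf{LOCAL}$ algorithm that solves every LLL instance with $n$ events, dependency degree at most $d\ge2$ and $pd^{1000}<1$, with high probability, in
\[
(\log\log n)^2\cdot 2^{O(\sqrt{\log\log\log n})}=(\log\log n)^{2+o(1)}
\]
rounds.
\end{theorem}

\paragraph{Almost lossless amplification (main technical contribution).}
We reduce an instance with $p\le d^{-\lambda}$ to one with exponent $\lambda^{\Omega(m)}$ on the $O(m)$-th power of the graph. After stretching distances by $(\log\log n)^{1+o(1)}$ in total, a random assignment solves the resulting instance.

\paragraph{A fast thinning lemma.}
Translating a solution back requires hitting sets that are sparse in every neighborhood. We compute them in $(\log\log n)^{1+o(1)}$ rounds, without a network decomposition.

\paragraph{What is not proved.}
We do not reach the conjectured exponent $1$. For all degrees, a bound of $O((\log\log n)^a)$ would derandomize every locally checkable problem with overhead $O(\log^a n)$ (Observation~\ref{obs:barrier}). The best published overhead is $\Ot(\log^2 n)$~\cite{GHK18,GG24}. So the exponent in Theorem~\ref{thm:main} cannot be lowered without progress on that question.

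\subsection{Content of the paper}
Section~\ref{sec:overview} gives an overview and lists the results we use. Sections~\ref{sec:rep} and~\ref{sec:thin} develop two combinatorial tools. Section~\ref{sec:layers} describes how assignments are repaired. Section~\ref{sec:amp} contains the amplification steps and the proof of Theorem~\ref{thm:main}. Section~\ref{sec:cons} gives two consequences.

\section{Technical Overview}\label{sec:overview}

Throughout, logarithms are binary and $\ell=\log\log n$.

\subsection{Structure of Amplification Arguments}

An amplification step for an instance on a graph $G$ has two parts.
\begin{itemize}
\item[(A)] \textbf{Helper instance.} Define an LLL on a power $G^r$ with a much better criterion. Its events say that some ball contains many unlucky places. We call $r$ the \emph{stretch}.
\item[(B)] \textbf{Repair.} Turn any solution of the helper instance into a solution of the original one.
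\end{itemize}
One recurses until the exponent $\lambda$ exceeds a large multiple of $\log n$, so $\log\lambda$ has to grow by a factor $\Theta(\ell)$. The running time is essentially the product of all stretches times the cost of one repair.

In~\cite{FGHMN26}, a step doubles $\log\lambda$ and has stretch $23$. The repair erases balls around the unlucky places and assigns them again. An event tolerates only $O(\lambda)$ such balls, because the analysis takes a union bound over their positions. The helper instance can therefore allow only $O(\lambda)$ unlucky places near an event, which limits the gain to a square.

\subsection{Our Approach (Informal)}

Suppose an event tolerates $k$ balls at a time. We allow $k^m$ unlucky places nearby and repair them in $O(m)$ \emph{sweeps}. In a sweep, each current center overwrites the variables in a ball around itself. An event touched by at most $k$ of these balls is safe afterwards. An event that is still unsafe is thus close to more than $k$ centers. We keep a $k^{-\Omega(1)}$ fraction of the centers, including one close to each unsafe event, and let their radii grow by an additive constant. The next sweep then overwrites each unsafe event completely. After $O(m)$ sweeps no event is close to more than $k$ centers.

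Two difficulties arise. First, $d$ is arbitrary, so the number of events near a center may be far larger than $\poly(\log n)$. We cannot impose a hitting constraint for each of them. The helper instance therefore guarantees that, whatever the earlier sweeps did, the unsafe events have few representatives.

Second, the centers must be thinned in about $\ell$ rounds. Halving them $\log k$ times, each time with a worst-case guarantee, would cost about $\ell\log k$ rounds. Instead, we let a weight on each center drift in small steps. A badly chosen step then does little harm, and one potential function limits how often each constraint suffers such a step.

\subsection{Related work}
Moser and Tardos~\cite{MT10} and Chung, Pettie and Su~\cite{CPS17} gave (poly)logarithmic algorithms. Davies~\cite{Dav23} reduced the $d^2$ term of~\cite{FG17} to $d/\log d$. Amplification of the criterion goes back to~\cite{FG17,GHK18}.

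The closest work is~\cite{FGHMN26}. From it we take the template (A)--(B), the helper events that bound the local independence number of unlucky events, and the use of ruling sets in the repair. Lemma~\ref{lem:one} below is a variant of their amplification lemma with a cheaper repair. The proof of Lemma~\ref{lem:rep} starts in the same way as their ruling set lemma.

Our tables resemble the resampling tables of~\cite{MT10}. Choosing a value that is good whatever the neighbors choose is in the spirit of Linial's color reduction~\cite{Lin92}. Growing radii additively while subsampling centers is the idea of the Baswana--Sen spanner~\cite{BS07}. The thinning lemma combines multiplicative weights with rounding by defective colorings~\cite{KS18,GK21}. A different fast derandomization of sampling appears in~\cite{GG24}.

\subsection{Notation and known results}

We write $B(v,r)$ for the set of vertices within distance $r$ of $v$. A set is \emph{separated} if its vertices have pairwise distance at least $3$. A \emph{$t$-ruling set} is an independent set that has a vertex within distance $t$ of every vertex. Nodes know $n$ and $d$, and variables have finite range. ``With high probability'' (w.h.p.) means with probability $1-n^{-\gamma}$ for any desired constant $\gamma$. We assume that $n$ is larger than a suitable constant, since otherwise the whole instance can be collected in $O(1)$ rounds.

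\begin{fact}[Shattering~\cite{BEPS16,GHMN26}]\label{f:shatter}
Let $F$ have $O(n)$ vertices and maximum degree at most $\Delta\ge2$. Let $W$ be a random vertex set with $\Pr[I\subseteq W]\le\Delta^{-c|I|}$ for every independent set $I$, where $c$ is a large enough constant. Then w.h.p.\ all components of $F[W]$ have $O(\Delta\log n)$ vertices.
\end{fact}

\begin{fact}[\cite{Gha16,GHMN26}]\label{f:mis}
In $O(\log\Delta)$ rounds one can compute an independent set such that w.h.p.\ the vertices it does not dominate induce components of size $\poly(\Delta)\log n$.
\end{fact}

\begin{fact}[\cite{GV07,SEW13}]\label{f:ruling}
An $O(\ell)$-ruling set of any $n$-node graph can be computed w.h.p.\ in $O(\ell)$ rounds.
\end{fact}

\begin{fact}[\cite{GG24}]\label{f:gg}
On $N$-node graphs with identifiers in $[\poly(N)]$, one can deterministically compute a maximal independent set (MIS) in $\Ot(\log^{5/3}N)$ rounds and an $O(\log\log N)$-ruling set in $\Ot(\log N)$ rounds.
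\end{fact}

\begin{fact}[\cite{Lin92,Kuh09,KS18}; see also~\cite{GK21}]\label{f:color}
In $O(\log^*n)$ rounds one can deterministically compute a proper coloring with $O(\Delta^2)$ colors. Given nonnegative edge weights and $\varepsilon>0$, one can in the same time compute a coloring with $O(\varepsilon^{-2})$ colors in which at most an $\varepsilon$ fraction of the weight at each vertex is monochromatic.
\end{fact}

\section{Choosing Representatives}\label{sec:rep}

Unlucky events may form huge cliques. The next lemma replaces them by few representatives, in time independent of the degree.

\begin{lemma}\label{lem:rep}
Let $H$ be a graph with at most $n$ vertices in which every ball of radius $2$ has independence number at most $Q$, where $2\le Q\le\poly(\log n)$. W.h.p.\ one can compute
\begin{enumerate}
\item[(a)] in $O(\ell)$ rounds, a set $P$ such that every vertex is within distance $2$ of $P$ and $H[P]$ has maximum degree $O(\log^2n)$;
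\item[(b)] in $\Ot(\ell^{5/3})$ rounds, a $3$-ruling set;
\item[(c)] in $\Ot(\ell)$ rounds, an $O(\log\ell)$-ruling set.
\end{enumerate}
\end{lemma}

\begin{proof}
A ball of radius $2$ is covered by the closed neighborhoods of a maximal independent subset, hence by $Q$ closed neighborhoods. By induction, a ball of radius $j\ge1$ is covered by $Q^{j-1}$ closed neighborhoods. Its independence number is therefore at most $Q^j$.

Compute a $t$-ruling set with $t=O(\ell)$ by Fact~\ref{f:ruling}, and assign every vertex to a nearest ruler. Each ruler computes an MIS of the subgraph induced by its cell. The union $U_1$ of these sets dominates $H$. A closed neighborhood meets at most $Q^{t+1}$ cells and contains at most $Q$ vertices of $U_1$ from each. So it contains at most $\Delta_1=Q^{t+2}$ vertices of $U_1$.

Let $\Delta_j=\Delta_1/(\log n)^{j-1}$. In iteration $j$, mark each vertex of $U_j$ with probability $\min\{1,c\log^2n/\Delta_j\}$, for a large constant $c$. Add the marked vertices to $P$. Obtain $U_{j+1}$ by removing them and their neighbors from $U_j$. W.h.p.\ every vertex whose closed neighborhood has more than $\Delta_{j+1}$ vertices of $U_j$ is removed. Hence closed neighborhoods in $H[U_j]$ have size at most $\Delta_j$ for all $j$, and w.h.p.\ each contains $O(\log^2n)$ marked vertices. Vertices marked in different iterations are not adjacent. After $O(\log\Delta_1/\ell)=O(\ell)$ iterations we have $\Delta_j<1$, so $U_j$ is empty and $P$ dominates $U_1$. This proves (a).

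For (b) and (c) it suffices to find an MIS, respectively an $O(\log\ell)$-ruling set, of $H[P]$. Apply Fact~\ref{f:mis}, which takes $O(\ell)$ rounds, and then Fact~\ref{f:gg} on the remaining components of size $N=\poly(\log n)$. As usual, identifiers are first replaced by an $O(N^2)$-coloring of a power of the remaining graph. The power is large enough that colors are distinct in the region that determines correctness at any one vertex. This costs a factor $O(\log^*n)$ by Fact~\ref{f:color}.
\end{proof}

\section{A Thinning Lemma}\label{sec:thin}

\begin{lemma}[Thinning]\label{lem:thin}
Let $m,k$ be integers with $1\le m\le\ell$ and $k\ge\ell^{40}$, and let $k\le M\le\min\{k^m,\log^2n\}$. Let $\cA$ and $\cC$ be families of subsets of a set $U$, with $|U|,|\cA|,|\cC|\le n$. Assume that
\begin{itemize}
\item every $A\in\cA$ has exactly $k$ elements, and every $C\in\cC$ has at most $M$ elements;
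\item every element lies in $\poly(\log n)$ sets of $\cA$ and in at most $M$ sets of $\cC$.
\end{itemize}
Then, in $O(m^{10}\ell\log^*n)$ rounds on the incidence graph, one can w.h.p.\ compute $U'\subseteq U$ such that $U'\cap A\ne\emptyset$ for all $A\in\cA$ and $|U'\cap C|\le Mk^{-1/10}$ for all $C\in\cC$.
\end{lemma}

The proof has a randomized pre-shattering step, followed by repetitions of the next deterministic phase.

\begin{lemma}[One phase]\label{lem:phase}
In the setting of Lemma~\ref{lem:thin}, one can deterministically compute in $O(m^{10}\log k\log^*n)$ rounds a set $U''\subseteq U$ with two properties. It contains at most $2Mk^{-0.21}$ elements of each $C\in\cC$. In each component of the incidence graph, it meets all but a $1/k$ fraction of the sets of $\cA$.
\end{lemma}

\begin{proof}
Fix a component, and let $N$ be its number of sets of $\cA$. All sums below are over this component. Put
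\[
\delta=\frac1{1000m},\quad \tau=\frac{\delta}{100},\quad \varepsilon=\frac{\delta^2\tau^2}{6},\quad T=\lceil2\delta^{-2}\ln k\rceil,\quad b=\lceil(m+4)\log k\rceil .
\]
Then $\delta^2T\le3\ln k$ and $\delta b\le0.009\ln k$. Also $k^{-0.4}\le\varepsilon$, because $k\ge\ell^{40}$ and $m\le\ell$.

\emph{The process.}
Each element $u$ has a weight $w_u$, initially $1$. It becomes \emph{selected} once $w_u\ge k^{1/4}$, and its weight then stays fixed. In each of $T$ steps, every unselected $u$ chooses a sign $\sigma_u\in\{\pm1\}$ and multiplies $w_u$ by $1+\delta\sigma_u$. Define
\[
V_A=\sum_{u\in A}w_u^2\quad(A\in\cA),\qquad V_C=M+\sum_{u\in C}w_u\quad(C\in\cC).
\]
The \emph{share} of an unselected $u\in A$ is $a^A_u=w_u^2/V_A$, and that of an unselected $u\in C$ is $a^C_u=w_u/V_C$. All other shares are $0$. The shares in any set $X$ sum to at most $1$. The \emph{bias} of $X$ in a step is $f_X=\sum_ua^X_u\sigma_u\in[-1,1]$.

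A set is \emph{live} while it has had fewer than $b$ faults and, if it belongs to $\cA$, contains no selected element. A live set has a \emph{fault} in a step if $|f_X|>\tau$. A set that reaches $b$ faults is \emph{lost}. The output $U''$ consists of the selected elements that lie in no lost set of $\cC$.

\emph{Sets that are not lost.}
A step multiplies $V_C$ by $1+\delta f_C$. If $C$ is not lost, then at the end
\[
V_C\le2M\exp(\delta\tau T+\delta b)\le2Mk^{0.04}.
\]
So $C$ has at most $2Mk^{-0.21}$ selected elements. If $C$ is lost, it contains no element of $U''$. This proves the first property.

For a live $A$, a step multiplies $V_A$ by $1+\delta^2+2\delta f_A$. This factor is at least $\exp(0.9\delta^2)$ without a fault, and at least $\exp(0.9\delta^2-4\delta)$ with one. If $A$ is live after $t$ steps, then
\begin{equation}\label{eq:VA}
V_A\ge k\exp(0.9\delta^2t-4\delta b)\ge k^{0.96}\exp(0.9\delta^2t).
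\end{equation}
A live $A$ also has $V_A<k\cdot k^{1/2}$. Hence no $A$ is live after $T$ steps. Each $A$ is then lost or contains a selected element. By~\eqref{eq:VA} and $V_C\ge k$, all shares in live sets are at most $k^{-0.4}\le\varepsilon$.

\emph{Choosing the signs.}
Give each set an importance $\pi_X$ that doubles at each of its faults. Initially $\pi_A=1$, and $\pi_C$ is the number of sets of $\cA$ that meet $C$. The initial total is at most $(1+kM)N\le k^{m+2}N$.

In a given step, let $\pi$ be the total importance of the live sets. For $u\ne u'$ let $W_{uu'}=\sum_{X\text{ live}}\pi_Xa^X_ua^X_{u'}$. These weights are nonnegative, and their sum over ordered pairs is at most $\pi$. Compute the weighted defective coloring of Fact~\ref{f:color} and go through its color classes. Each $u$ chooses $\sigma_u$ so that $\sigma_u\sum_{u'}W_{uu'}\sigma_{u'}\le0$, where $u'$ ranges over the earlier classes. Pairs with different colors then contribute at most $0$ in total, so
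\[
\sum_{X\text{ live}}\pi_Xf_X^2=\sum_{X\text{ live}}\pi_X\sum_u(a^X_u)^2+\sum_{u\ne u'}W_{uu'}\sigma_u\sigma_{u'}\le2\varepsilon\pi .
\]
The sets with a fault in this step thus have importance at most $2\varepsilon\pi/\tau^2=\delta^2\pi/3$.

\emph{Few sets are lost.}
Over all steps, the total importance grows by a factor at most $\exp(\delta^2T/3)\le k$. The lost sets therefore have total initial importance at most $k^{m+3}N/2^b\le N/k$. A set $A$ missed by $U''$ is lost or meets a lost $C$. By the choice of initial importances, there are at most $N/k$ such sets.

There are $T=O(m^2\log k)$ steps, each taking $O(\varepsilon^{-2}+\log^*n)=O(m^8+\log^*n)$ rounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Sample each element with probability $k^{-1/2}$. Call $C\in\cC$ \emph{overloaded} if it has more than $2M/\sqrt k$ sampled elements. Put into $U'$ every sampled element that lies in no overloaded set. By a Chernoff bound, a given $A$ is missed with probability at most
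\[
e^{-\sqrt k}+kMe^{-\sqrt k/3}\le2^{-\ell^2}.
\]

This event depends only on elements within distance $3$ of $A$ in the incidence graph. Let $F$ be the graph on $\cA$ that joins sets at incidence distance at most $6$. It has degree $\poly(\log n)=2^{O(\ell)}$. The members of an independent set of $F$ are missed independently. By Fact~\ref{f:shatter}, w.h.p.\ the missed sets induce components of size $N=\poly(\log n)$ in $F$.

Delete the sets of $\cA$ that are hit and the elements that lie in no missed set. In each component of the remaining incidence graph, the sets of $\cA$ are connected in $F$, so there are at most $N$ of them. Apply Lemma~\ref{lem:phase} repeatedly, each time adding $U''$ to $U'$ and deleting the sets of $\cA$ that were hit. After $\lfloor\log_kN\rfloor+1=O(\ell/\log k)\le k^{0.1}$ phases none remains. For every $C$,
\[
|U'\cap C|\le2Mk^{-1/2}+2Mk^{-0.11}\le Mk^{-0.1}.\qedhere
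\]
\end{proof}

\section{Repairing an Assignment in Sweeps}\label{sec:layers}

We use the following normal form.

\begin{definition}
A \emph{$(d,\lambda)$-instance} consists of a graph $G$ with $|B(v,1)|\le d$ for all $v$, where $d\ge2$, and an independent variable $X_u$ at each vertex $u$. Each vertex $v$ has an event $E_v$ that is determined by the variables in $B(v,1)$ and has probability at most $d^{-\lambda}$.
\end{definition}

Here $|B(v,r)|\le d^r$, and events at separated vertices use disjoint variables.

\subsection{Tables and layers}

Fix positive integers $k,h,M$ and radii $\rho_1\le\dots\le\rho_h=R$. Put
\[
J=kh,\qquad K=JMd^{R+1}.
\]
A \emph{layer} is a triple $(c,i,s)$ with a center $c\in V(G)$, an index $i\in[h]$ and a seed $s\in[K]$. It \emph{covers} the vertices of $B(c,\rho_i)$. It \emph{touches} $v$ if it covers a vertex of $B(v,1)$.

The \emph{table} at a vertex $u$ consists of independent copies of $X_u$. There is one base entry, and one entry for each layer that covers $u$. A sequence $L$ of layers defines an assignment $x^L$. In it, $u$ takes the entry of the last layer of $L$ that covers $u$, or the base entry if there is none. For fixed $L$, the assignment $x^L$ has the original product distribution. We write $LL'$ for concatenation.

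\begin{definition}
A \emph{trap} of $v$ is a sequence $L$ of at most $J$ layers touching $v$, one of which covers all of $B(v,1)$, such that $E_v$ holds under $x^L$. Traps are \emph{disjoint} if they have no layer in common.

A vertex $v$ is \emph{$L$-fragile} if $E_v$ holds under $x^{LL'}$ for some sequence $L'$ of at most $J$ layers touching $v$. It is \emph{fragile} if this is so for the empty sequence $L$.
\end{definition}

\begin{lemma}\label{lem:table}
Suppose every vertex is touched by fewer than $Z$ layers, and let $q=Z^Jd^{-\lambda}$.
\begin{enumerate}
\item[(a)] A given vertex has $M$ pairwise disjoint traps with probability at most $q^M$.
\item[(b)] For a fixed sequence $L$ and a fixed separated set $I$, all vertices of $I$ are $L$-fragile with probability at most $q^{|I|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $Z^J$ sequences of length at most $J$ consist of layers touching $v$. For each of them, $E_v$ holds with probability at most $d^{-\lambda}$, whether or not a fixed $L$ precedes it.

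A sequence that covers $B(v,1)$ reads only entries of its own layers there. So disjoint sequences of this kind are traps independently, and (a) follows by a union bound. Whether $v$ is $L$-fragile depends only on the tables in $B(v,1)$, which gives (b).
\end{proof}

\subsection{Sweeps}

Now fix tables in which no vertex has $M$ pairwise disjoint traps. Each $v$ picks a maximal family of pairwise disjoint traps and \emph{forbids} all their layers. A layer that no vertex forbids is \emph{allowed}. By maximality,
\begin{equation}\label{eq:notrap}
\text{no trap consists of allowed layers only.}
\end{equation}
Each vertex forbids fewer than $JM$ layers, and the layers centered at $c$ touch at most $d^{R+1}$ vertices. By the choice of $K$, every pair $(c,i)$ has a seed $s$ for which $(c,i,s)$ is allowed.

\emph{Sweep $i$} takes a set $S_i$ of centers. Each $c\in S_i$ picks an allowed layer $(c,i,s)$. These layers are appended to the current sequence in the order of the identifiers of their centers. Let $L_i$ be the sequence after sweep $i$, with $L_0$ empty.

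For $0\le i\le h$, let $D_i$ be the set of \emph{unsafe} vertices: those $v$ for which $E_v$ holds under $x^{L_iL'}$ for some sequence $L'$ of at most $k(h-i)$ allowed layers touching $v$. Every vertex of $D_i$ is $L_i$-fragile. If $D_i=\emptyset$, then $x^{L_i}$ is a solution. A sweep and the set $D_i$ can be computed in $O(R)$ rounds.

\begin{lemma}[Sweep lemma]\label{lem:sweep}
Suppose every vertex of $D_{i-1}$ is within distance $\rho_i-1$ of $S_i$. Then every $v\in D_i$ has more than $k$ centers of $S_i$ within distance $\rho_i+1$.
\end{lemma}

\begin{proof}
Suppose $v\in D_i$ has at most $k$ such centers. Then the layers of sweep $i$ that touch $v$ form a sequence $L''$ of length at most $k$. Let $L'$ witness $v\in D_i$.

The sequence $L''L'$ consists of at most $k(h-i+1)\le J$ allowed layers touching $v$, and $E_v$ holds under $x^{L_{i-1}L''L'}$. Hence $v\in D_{i-1}$. By assumption, some layer of $L''$ covers all of $B(v,1)$. The prefix $L_{i-1}$ therefore has no effect on $E_v$, and $L''L'$ is a trap of $v$. This contradicts~\eqref{eq:notrap}.
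\end{proof}

\section{The LLL Algorithm: Amplification and Analysis}\label{sec:amp}

In both steps below, the variables of the helper instance are the tables. The helper instance can be constructed in a number of rounds proportional to its stretch.

\subsection{Amplification with one sweep}

This step is used only to raise $\lambda$ to $\poly(\ell)$, where the thinning lemma applies.

\begin{lemma}\label{lem:one}
Consider a $(d,\lambda)$-instance on $G$ with $990\le\lambda\le\log^2n$ and $d\ge\lambda/20$. There is a $(d^9,\lambda^2/700)$-instance on $G^9$, any solution of which can be turned into a solution of the original instance in $\Ot(\ell^{5/3})$ rounds on $G$, w.h.p.
\end{lemma}

\begin{proof}
Take $h=1$, $R=\rho_1=7$, $k=J=\lfloor\lambda/36\rfloor$ and $M=k+1$. A vertex is touched by at most $Kd^8=k(k+1)d^{16}$ layers. Since $k(k+1)<\lambda^2/400\le d^2$, we may take $Z=d^{18}$. Then $q\le d^{-\lambda/2}$.

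The helper event at $v$ holds if $v$ has $M$ pairwise disjoint traps, or if $B(v,8)$ contains $M$ separated fragile vertices. It depends on the tables in $B(v,9)$. By Lemma~\ref{lem:table}, its probability is at most
\[
q^M+(d^8q)^M\le2d^{-(\lambda/2-8)\lambda/36}\le d^{-9\lambda^2/700}.
\]

Fix a solution of the helper instance. Independent sets of $G^2[D_0]$ are separated sets of fragile vertices, so Lemma~\ref{lem:rep} applies to this graph with $Q=k$. Part (b) gives a separated set $S_1\subseteq D_0$ within distance $6=\rho_1-1$ of every vertex of $D_0$. Perform one sweep. No vertex has more than $k$ centers within distance $8$, so $D_1=\emptyset$ by Lemma~\ref{lem:sweep}.
\end{proof}

\subsection{Amplification with many sweeps}

From now on $m=2^{\lceil\sqrt{\log\ell}\rceil}$. Note that $m\le\ell$ and $m=\omega(\log\ell)$.

\begin{lemma}\label{lem:many}
Consider a $(d,\lambda)$-instance on $G$ with $\ell^{81}\le\lambda\le\log^2n$. Let
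\[
k=\lfloor\sqrt\lambda\rfloor,\qquad M=\min\{k^m,\lfloor\log^2n\rfloor\},\qquad r=122m+3 .
\]
There is a $(d^r,M)$-instance on $G^r$, any solution of which can be turned into a solution of the original instance in $m^{O(1)}\ell$ rounds on $G$, w.h.p.
\end{lemma}

\begin{proof}
Take $h=10m$ and $\rho_i=m+6i$. Then $R=61m$ and $r=2R+3$. Let $Z=1+hKd^{2R+2}$, which exceeds the number of layers centered in any ball of radius $2R+2$. We have $\log_dZ=O(\ell)$ and $J=O(\ell k)$. As $k\ge\ell^{40}$, it follows that $J\log_dZ\le k^2/4\le\lambda/4$. Hence
\begin{equation}\label{eq:q}
q\le d^{-3\lambda/4}\qquad\text{and}\qquad Z^2q\le d^{-\lambda/2}.
\end{equation}

\emph{The helper instance.}
The event at $v$ holds if one of the following does.
\begin{itemize}
\item[(H1)] $v$ has $M$ pairwise disjoint traps.
\item[(H2)] $B(v,2R+2)$ contains $M$ separated fragile vertices.
\item[(H3)] For some sequence $L$ of at most $hM$ layers centered in $B(v,2R+2)$, the ball $B(v,R+1)$ contains $hM$ separated $L$-fragile vertices.
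\end{itemize}
This event depends on the tables in $B(v,r)$. We apply Lemma~\ref{lem:table} with a union bound over the separated sets and, for (H3), over the sequences $L$. By~\eqref{eq:q}, the probability is at most
\[
q^M+(Zq)^M+(Z^2q)^{hM}\le3d^{-\lambda M/2}\le(d^r)^{-M}.
\]

\emph{The repair.}
Fix a solution of the helper instance and put $M_i=Mk^{-(i-1)/10}$. We construct sets $S_1\supseteq S_2\supseteq\cdots$, performing sweep $i$ with $S_i$, and maintain:
\begin{itemize}
\item[(I1)] every vertex of $D_{i-1}$ is within distance $\rho_i-1$ of $S_i$;
\item[(I2)] $|S_i\cap B(c,2R+2)|\le M_i$ for all $c\in S_i$.
\end{itemize}

Since (H2) holds nowhere, Lemma~\ref{lem:rep}(c) applies to $G^2[D_0]$. It gives a separated set $S_1\subseteq D_0$ within distance $O(\log\ell)\le m$ of every vertex of $D_0$. Moreover,
\begin{equation}\label{eq:S1}
|S_1\cap B(v,2R+2)|<M\qquad\text{for all }v.
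\end{equation}
Thus (I1) and (I2) hold for $i=1$.

Suppose they hold for $i$, and perform sweep $i$. By Lemma~\ref{lem:sweep}, every $v\in D_i$ has more than $k$ centers of $S_i$ within distance $\rho_i+1\le R+1$. These centers are pairwise within distance $2R+2$. If $M_i\le k$, then (I2) forces $D_i=\emptyset$, and we output $x^{L_i}$. This happens for some $i\le h$, because $M\le k^m$.

Assume now that $M_i>k$. We first bound the unsafe set. For any $v$, only layers centered in $B(v,2R+2)$ touch vertices of $B(v,R+1)$. By~\eqref{eq:S1}, the sequence $L_i$ contains at most $hM$ such layers. Since (H3) does not hold at $v$,
\begin{equation}\label{eq:Di}
B(v,R+1)\text{ contains fewer than }hM\text{ separated vertices of }D_i .
\end{equation}
The sequence $L_i$ depends on the tables, but this is harmless because (H3) ranges over all sequences.

By~\eqref{eq:Di}, Lemma~\ref{lem:rep}(a) applies to $G^2[D_i]$. It gives $P_i\subseteq D_i$ within distance $4$ of every vertex of $D_i$, such that $G^2[P_i]$ has degree $O(\log^2n)$. Using~\eqref{eq:Di} again, each ball of radius $R+1$ contains $O(hM\log^2n)=\poly(\log n)$ vertices of $P_i$.

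For $w\in P_i$, let $A_w$ be a set of $k$ centers of $S_i$ within distance $\rho_i+1$ of $w$. Apply Lemma~\ref{lem:thin}, with $M_i$ in place of $M$, to
\[
U=S_i,\qquad\cA=(A_w)_{w\in P_i},\qquad\cC=\bigl(S_i\cap B(c,2R+2)\bigr)_{c\in S_i}.
\]
Each center lies in $\poly(\log n)$ sets of $\cA$, as just shown. By (I2) and symmetry, each center lies in at most $M_i$ sets of $\cC$. Let $S_{i+1}$ be the output.

The bound on $|S_{i+1}\cap C|$ gives (I2) for $i+1$. Every vertex of $D_i$ is within distance $4$ of some $w\in P_i$, and $S_{i+1}$ meets $A_w$. So the vertex is within distance $\rho_i+5=\rho_{i+1}-1$ of $S_{i+1}$, which gives (I1).

One round on the incidence graph takes $O(R)=O(m)$ rounds on $G$. There are at most $10m$ sweeps, so the repair takes $m^{O(1)}\ell$ rounds.
\end{proof}

\subsection{Distributed LLL: Proof of Theorem~\ref{thm:main}}

Let $d_0\ge2$ be the given bound on the dependency degree, and let $d=d_0+1$. Give each variable to one event that depends on it, and merge the variables given to the same event. Every event is now determined by the variables in its closed neighborhood in the dependency graph $G$.

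\paragraph{Small degrees.}
Suppose $d\le50$. Color $G^2$ with $O(1)$ colors and fix the variables one color class at a time. A variable affects at most $d$ events. Among those with positive conditional probability, the factors by which these probabilities change have expected sum at most $d$. We choose a value for which the sum is at most $d$. Each event has at most $d$ variables, so its final conditional probability is at most $50^{50}\cdot2^{-1000}<1$. It is therefore $0$. This takes $O(\log^*n)$ rounds.

\paragraph{The chain of instances.}
If $d\ge51$, then $d_0^{-1000}\le d^{-990}$. So we have a $(d,990)$-instance, and $d\ge990/20$.

Apply Lemma~\ref{lem:one} until $\lambda\ge\ell^{81}$. The condition $d\ge\lambda/20$ is preserved. Each application squares $\lambda/700$, so $O(\log\log\ell)$ applications suffice. Their total stretch is $9^{O(\log\log\ell)}=\poly(\log\ell)$.

Next apply Lemma~\ref{lem:many} until $\lambda=\lfloor\log^2n\rfloor$. Let $t$ be the number of applications. Each one except the last multiplies $\log\lambda$ by at least $m/3$, and $\log\lambda\le2\ell$ throughout. Hence $(m/3)^{t-1}\le2\ell$ and $t=O(\sqrt{\log\ell})$. The total stretch of these applications is at most
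\[
(125m)^t=375^t(m/3)^t\le375^t\,m\ell=\ell\cdot2^{O(\sqrt{\log\ell})}.
\]

\paragraph{Solving the chain.}
The events of the last instance have probability at most $2^{-\lfloor\log^2n\rfloor}$, so a random assignment solves it w.h.p. We then run the repairs in reverse order. Each uses fresh randomness and works for every solution of its helper instance. All of them therefore succeed w.h.p.

A repair from Lemma~\ref{lem:many} takes $m^{O(1)}\ell$ rounds on a power of $G$ with exponent at most $\ell\cdot2^{O(\sqrt{\log\ell})}$. A repair from Lemma~\ref{lem:one} takes $\Ot(\ell^{5/3})$ rounds on a power with exponent $\poly(\log\ell)$. The total is $\ell^2\cdot2^{O(\sqrt{\log\ell})}$ rounds on $G$.\qed

\section{Consequences for Locally Checkable Problems}\label{sec:cons}

Consider a problem whose solutions can be checked within radius $r\ge1$, and a $T$-round algorithm for it that uses finitely many random bits. As in~\cite{CP19}, take the random strings of the nodes as variables and the failed checks as bad events. On a graph of maximum degree $\Delta$, the dependency degree is at most $(\Delta+1)^{2(T+r)}$. One round on the dependency graph costs $O(T+r)$ rounds. Theorem~\ref{thm:main} gives the following.

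\begin{corollary}
Suppose each check fails with probability at most $(\Delta+1)^{-2001(T+r)}$. Then the problem can be solved w.h.p.\ in $(T+r)(\log\log n)^{2+o(1)}$ rounds, for every $\Delta\ge1$.
\end{corollary}

The same reduction, combined with the argument of Chang, Kopelowitz and Pettie~\cite{CKP19}, shows what a smaller exponent would entail.

\begin{observation}\label{obs:barrier}
Suppose Theorem~\ref{thm:main} held with $O((\log\log n)^a)$ rounds. Consider a problem checkable within radius $r$ whose $n$-node inputs have $\poly(n)$ bits. If it has a $T$-round algorithm with failure probability at most $n^{-1001}$, then it has a deterministic $O((T+r)\log^an)$-round algorithm.
\end{observation}

\begin{proof}
The LLL instance above has $d\le n$, so $pd^{1000}<1$. There are $2^{\poly(n)}$ inputs, identifiers included. Run the LLL algorithm with a size parameter $n'=2^{\poly(n)}$ that exceeds this number, as if the instance were padded with isolated empty events. It takes $O(\log^an)$ rounds on the dependency graph and fails with probability at most $1/n'$. By a union bound, some fixed assignment of random strings to identifiers succeeds on every input.
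\end{proof}

\end{document}
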